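\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\F}{\mathcal F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

\begin{document}

\title[Hybrid sup-norm bounds outside a lacunary set]{The hybrid sup-norm exponent $3/16$ for Maass newforms outside a lacunary set}
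\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an $L^2$-normalized Hecke--Maass newform of level $N$, trivial character and eigenvalue $\lambda$. Write $N=N_0N_1$, where $N_0^2$ is the largest square dividing $N$. We prove that
$$\|f\|_\infty\ll_\eps N_0^{1/8+\eps}N_1^{1/4+\eps}\lambda^{3/16+\eps}$$
unless $f$ lies in an exceptional set that is doubly exponentially sparse. For square $N$ the bound is $(N\lambda)^{3/16+\eps}$. The exceptions with $N\lambda\le Z$ fall into $O_\eps(\log\log Z)$ classes, each consisting of twists of one form or of dihedral forms from one quadratic field. In particular, the bound $\lambda^{3/16+\eps}$, which Iwaniec and Sarnak obtained conditionally, holds for all but $O_\eps(\log\log Z)$ of the forms on the modular surface with $\lambda\le Z$. We also treat arbitrary characters.

The proof combines a log-free large sieve for adjoint lifts with a bound for the matrix coefficients of $p$-adic newforms that is uniform in the prime and in the representation.
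\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Let $f$ be a Hecke--Maass cuspidal newform of weight $0$, level $N$, character $\chi$ and eigenvalue $\lambda$, with $L^2$-norm $1$ for the probability measure on $Y_0(N)$. Let $N_0^2$ be the largest square dividing $N$ and let $M$ be the conductor of $\chi$. Put $N_1=N/N_0$ and $M_1=M/\gcd(M,N_1)$. Building on work of Iwaniec--Sarnak \cite{IS} and Templier \cite{Te}, Saha \cite{Sa} proved
\begin{equation}\label{e:saha}
\|f\|_\infty\ll_\eps (N\lambda)^\eps N_0^{1/6}N_1^{1/3}M_1^{1/2}\lambda^{5/24}.
\end{equation}
He singles out two difficulties. One is to lower the exponent $5/24$. The other is to go below $N^{1/4}$, which is all that \eqref{e:saha} gives for square $N$.

We do both at once, at the cost of a very thin set of exceptions. Let $N_*$ be the largest divisor of $N_0$ coprime to $M$. By a \emph{class} we mean either the set of all twists of one newform, or the set of all dihedral newforms induced from one quadratic field.

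\begin{theorem*}[see Theorem \ref{t:main}]
For each $\eps>0$ there is a set $\mathcal E_\eps$ of newforms with the following properties.
\begin{enumerate}
\item Every $f\notin\mathcal E_\eps$ satisfies
$$\|f\|_\infty\ll_\eps (N\lambda)^\eps N^{1/4}N_*^{-1/8}M_1^{1/2}\lambda^{3/16}.$$
\item For every $Z\ge2$, the members of $\mathcal E_\eps$ with $Z<N\lambda\le Z^2$ lie in $O_\eps(1)$ classes.
\end{enumerate}
\end{theorem*}

All levels, characters and eigenvalues are counted together in (2). At level one there are no dihedral forms, and no two forms are twists of each other. So we obtain the following.

\begin{corollary*}
Of the roughly $Z/12$ Hecke--Maass cusp forms for $\SL_2(\Z)$ with $\lambda\le Z$, all but $O_\eps(\log\log Z)$ satisfy $\|f\|_\infty\ll_\eps\lambda^{3/16+\eps}$.
\end{corollary*}

For trivial $\chi$ we have $N_*=N_0$, and each level exponent in \eqref{e:saha} is multiplied by $3/4$. The table lists the resulting exponents for $N=p^n$. The implied constants do not depend on $p$.
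$$
\begin{array}{lccccccc}
\toprule
 & N=p & p^2 & p^3 & p^4 & p^5 & n\to\infty & \lambda\\
\midrule
\text{the bound \eqref{e:saha}} & 1/3 & 1/4 & 5/18 & 1/4 & 4/15 & 1/4 & 5/24\\
\text{our theorem} & 1/4 & 3/16 & 5/24 & 3/16 & 1/5 & 3/16 & 3/16\\
\bottomrule
\end{array}
$$

The theorem assumes no unproved hypothesis. However, we are \emph{not} able to show that $\mathcal E_\eps$ is finite, and for its members we prove nothing beyond \eqref{e:saha}.

\subsection{Organization of this paper}
The rest of the introduction discusses earlier work and the method. Section \ref{s:local} contains the $p$-adic results. Section \ref{s:sieve} defines the exceptional set and counts it. Section \ref{s:global} proves the sup-norm bound.

\subsection{Earlier work}
For squarefree $N$, Khayutin, Nelson and Steiner \cite{KNS} used theta functions to prove $\|f\|_\infty\ll_{\lambda,\eps}N^{1/4+\eps}$. For $N=p^n$ with $p$ fixed, Hu and Saha \cite{HS} reached $N^{5/24+\eps}$ on compact arithmetic surfaces. Assing and Toma \cite{AT} then proved the hybrid bound $(N\lambda)^{5/24+\eps}$ on $Y_0(p^{4n})$, again with $p$ fixed. These results have no exceptional set.

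The exponent $3/16$ goes back to Iwaniec and Sarnak. They observed that it follows at level one from a lower bound of the shape
\begin{equation}\label{e:hyp}
\sum_{\ell\le L}|\lambda_f(\ell)|\gg L^{1-\eps}
\end{equation}
for $L$ a small power of $\lambda$. Young \cite{Yo} established this exponent for Eisenstein series, and Huang \cite{Hu} for dihedral forms of fixed level. Jung \cite{Ju} deduced it for almost all level one forms in short intervals from an estimate for the variance of shifted convolution sums.

\subsection{Amplifiers and the large sieve}
If \eqref{e:hyp} fails, then $|\lambda_f(p)|^2-1$ is negative for nearly all small primes. Raising the sum over these primes to a bounded power gives a long Dirichlet polynomial that is large at the adjoint lift of $f$. A large sieve that loses no logarithm allows this for only boundedly many adjoint lifts.

This is the scheme of Linnik's theorem on the least quadratic non-residue \cite{Li}, which Duke and Kowalski \cite{DK} carried over to automorphic forms. We remove the logarithm with Selberg weights that depend on the representation, as in \cite{ST,BTZ}. The argument is given in full and does not use the Ramanujan conjecture.

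\subsection{Matrix coefficients and Whittaker functions}
We use the generating domain and the ramified test functions of \cite{Sa}. These test functions are truncated matrix coefficients, and in \cite{Sa} they are bounded by $1$. We show that they exhibit square-root decay away from the normalizer of the diagonal torus. For fixed $p$, estimates of this kind are due to Hu and Saha \cite{HS}. Our proof splits the newform into microlocalized pieces, in the spirit of \cite{Ne,HNS}, and uses Weil's bounds for the conductors $p^2$ and $p^3$.

The Whittaker expansion bound of \cite{Sa} contains a term of size $N_0^{1/2}$, which allows for peaks of the local Whittaker function and is too large for us. We majorize the square of the Whittaker function by the Fourier transform of the matrix coefficient along a unipotent subgroup. In this way one local estimate controls both the Whittaker expansion and the pre-trace formula.

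\subsection{Notations}
We write $a(y)=\mat{y}{0}{0}{1}$, $n(x)=\mat{1}{x}{0}{1}$, $w=\mat{0}{1}{-1}{0}$ and $E=\mat{0}{1}{0}{0}$. The $p$-adic valuation is $v_p$, and $\omega(N)$ is the number of primes dividing $N$. Implied constants may depend on $\eps$ and on the parameter $\eta$ of Section \ref{s:sieve}. In Section \ref{s:local} they are absolute.

\section{Local calculations}\label{s:local}

\subsection{Preliminaries}
Let $\pi$ be a generic irreducible unitary representation of $\GL_2(\Q_p)$ with conductor exponent $n=a(\pi)\ge1$ and central character $\omega_\pi$. Put
$$n_0=\lfloor n/2\rfloor,\quad n_1=n-n_0,\quad e=n_1-n_0,\quad m_1=\max(0,a(\omega_\pi)-n_1).$$
Let $\psi$ be an additive character of conductor $\Z_p$, and give $\Z_p^\times$ multiplicative volume $1$. Define
$$\OO=\left\{\begin{bmatrix}a&p^eb\\c&d\end{bmatrix}: a,b,c,d\in\Z_p\right\},\qquad K^0=\OO^\times.$$
In this section the coordinates $a,b,c,d$ on $\OO$ always have this meaning. Let $\DD_i\subset\OO$ be the order defined by $b\equiv c\equiv0\pmod{p^i}$. If $e=0$, let $\DD_i'=w\DD_i$, which is defined by $a\equiv d\equiv 0\pmod{p^i}$. Both lattices contain $p^i\OO$ and have index $p^{2i}$ in $\OO$. A nilpotent matrix has $d=-a$ and $a^2=-p^ebc$. Hence
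\begin{equation}\label{e:nilp}
\text{every nilpotent element of $\DD_i$ lies in $p^i\OO$.}
\end{equation}

Let $W_\pi$ be the Whittaker newform with $W_\pi(1)=1$, in the convention of \cite{Sa}. The standard formulas give $\int|W_\pi(a(y))|^2d^\times y\le2$. They also show that $W_\pi(a(y))$ is supported on $\Z_p^\times$ when $n\ge2$ and $a(\omega_\pi)<n$.

Let $v$ be the unit vector proportional to $\pi(a(p^{n_1}))W_\pi$. Up to scalars it is the only vector on which $\DD_{n_0}^\times$ acts by $\omega_\pi(a)$. Put
$$\Phi(g)=\langle\pi(g)v,v\rangle\qquad(g\in K^0).$$

\subsection{Decay of the matrix coefficient}
For $g\in K^0$ put
$$i(g)=\min(v_p(ac),v_p(bd),n_0).$$
Either $ad$ is a unit, or $e=0$ and $bc$ is a unit. So $g$ lies in $\DD_{i(g)}$ or in $\DD'_{i(g)}$.

\begin{proposition}\label{p:decay}
Suppose that $n\ge2$ and that $\omega_\pi$ is unramified. Then $\Phi(g)\ll p^{i(g)-n_0/2}$ for all $g\in K^0$.
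\end{proposition}

We keep these hypotheses until the proof is complete. Write $\psi_0(x)=\psi(x/p^{n_0})$. In the Kirillov model $v$ is the characteristic function of $p^{-n_1}\Z_p^\times$. Conjugation by $w_e=\mat{0}{p^e}{1}{0}$ interchanges $a$ with $d$ and $b$ with $c$, so $v$ is an eigenvector of $w_e$.

\begin{lemma}\label{l:pieces}
Let $1\le r\le n/3$, and let $J\subset K^0$ be defined by
$$a\equiv d\equiv1\pmod{p^r},\qquad b\equiv c\equiv0\pmod{p^{n_0-r}}.$$
For $x\in(\Z/p^r)^\times$ let $v_x$ be the characteristic function of $p^{-n_1}(x+p^r\Z_p)$. Then there is a unit $\kappa$ such that $J$ acts on $v_x$ by $\psi_0(bx+c\kappa/x)$, for every $x$.
\end{lemma}

\begin{proof}
As $n-2r\ge r$, the set $J$ is a group. The map $J\to(\Z/p^{n_0})^2$ given by $(b,c)$ is a homomorphism. Let $V$ be the space of vectors fixed by its kernel.

Decompose $V$ under $a(\Z_p^\times)$, according to characters $\mu$ of $(\Z/p^r)^\times$. The group $\DD_{n_0}^\times$ acts on the $\mu$-part by $\mu(a/d)$. After twisting by $\mu\circ\det$ and translating, this part becomes the space of vectors of level $p^n$ in $\pi\otimes\mu$. Recall the inequality \cite{AL}
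$$a(\sigma\otimes\mu)\le\max\big(a(\sigma),\,a(\mu)+a(\omega_\sigma),\,2a(\mu)\big).$$
We apply it to $(\pi,\mu)$ and to $(\pi\otimes\mu,\mu^{-1})$. Since $2r<n$, we get $a(\pi\otimes\mu)=n$. So each $\mu$-part is a line, supported on $p^{-n_1}\Z_p^\times$. Hence the $v_x$ form a basis of $V$.

The upper unipotent elements of $J$ act on the $v_x$ by the distinct characters $\psi_0(bx)$. As $J$ acts on $V$ through an abelian quotient, it acts on $v_x$ by $\psi_0(bx+cx^*)$ for some $x^*\in\Z/p^r$. Conjugation by $a(\Z_p^\times)$ shows that $xx^*$ is independent of $x$. Conjugation by $w_e$ shows that $x^*$ is a unit.
\end{proof}

\subsubsection*{Proof of Proposition \ref{p:decay} for $n\ge4$}
Put $r=\lfloor n_0/2\rfloor$, $i=i(g)$ and $\Delta=\det g$. Since $|\Phi|\le1$, we may assume $i\le r$. We have $v=\sum_xv_x$ and $\|v_x\|^2\asymp p^{-r}$.

The normal subgroup $1+p^{n_0-r}\OO$ of $K^0$ lies in $J$ and acts on the $v_x$ by distinct characters. So for each $x$ there is at most one $x'$ with $\langle\pi(g)v_x,v_{x'}\rangle\ne0$. The vector $v_{x'}$ is fixed by $a(1+p^r\Z_p)$. Projecting $\pi(g)v_x$ onto the vectors fixed by this group, we obtain
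\begin{equation}\label{e:rho}
\Phi(g)\ll p^{-r}\sum_x\rho_x^{1/2}.
\end{equation}
Here $\rho_x\in[0,1]$ is the average of $\langle\pi(h_\tau)v_x,v_x\rangle/\|v_x\|^2$ over $\tau\in p^r\Z_p$, and
$$h_\tau=g^{-1}a(1+\tau)g=1+\frac{\tau}{\Delta}\begin{bmatrix}ad&p^ebd\\-ac&-p^ebc\end{bmatrix}.$$
If $h_\tau\in J$, then it acts on $v_x$ by $\psi_0(\tau(bdx-ac\kappa/x)/\Delta)$. This applies whenever $p^{n_0-r}\mid\tau$. So $\rho_x=0$ unless
\begin{equation}\label{e:cong}
bdx^2\equiv\kappa ac\pmod{p^r}.
\end{equation}
This congruence has at most $4p^i$ unit solutions. Thus $\Phi(g)\ll p^{i-r}$, which suffices if $n_0$ is even or $p=2$.

Now let $n_0=2r+1$ and let $p$ be odd. If $i\ge1$, then $h_\tau\in J$ for all $\tau\in p^r\Z_p$. So \eqref{e:cong} improves to $(bd/p)x^2\equiv\kappa(ac/p)\pmod{p^r}$. This has at most $2p^{i-1}$ solutions, and $\Phi(g)\ll p^{i-1-r}$.

If $i=0$, then \eqref{e:cong} has at most two solutions, and it has none unless $abcd$ is a unit. Let $x$ be a solution, let $v_p(\tau)=r$, and put $t=a(1+p^r)$. Then
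$$h_\tau^{-1}th_\tau t^{-1}\equiv1+\frac{p^r\tau}{\Delta}\begin{bmatrix}0&p^ebd\\ac&0\end{bmatrix}\pmod{p^{3r}\OO},$$
and $3r\ge n_0$. So $t$ acts on $\pi(h_\tau)v_x$ by $\psi_0(p^r\tau(bdx+ac\kappa/x)/\Delta)$. This is not $1$, because $bdx+ac\kappa/x\equiv2bdx\pmod p$. As $t$ fixes $v_x$, the vectors $v_x$ and $\pi(h_\tau)v_x$ are orthogonal. Hence $\rho_x\le1/p$, and \eqref{e:rho} gives $\Phi(g)\ll p^{-r-1/2}$. \qed

\subsubsection*{Proof of Proposition \ref{p:decay} for $n=2,3$}
We may assume that $i(g)=0$ and that $p$ is odd. We must show $\Phi(g)\ll p^{-1/2}$.

If $n=3$, apply Lemma \ref{l:pieces} with $r=1$. After multiplying $g$ by a diagonal matrix we may assume $g\in J$. Then
$$\Phi(g)=\frac1{p-1}\sum_{x\in\mathbb F_p^\times}\psi_0(bx+c\kappa/x),$$
where $b$ and $c$ are not both divisible by $p$. The claim follows from Weil's bound for Kloosterman sums.

Let $n=2$. Then $\Phi$ is a function on $\mathrm{PGL}_2(\mathbb F_p)$, and at most one entry of $g$ vanishes modulo $p$. If one does, we multiply by $w_e$ on the left or right to make $g$ upper triangular. The Kirillov model then gives $|\Phi(g)|=1/(p-1)$. So assume that $abcd$ is a unit.

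The representation $\sigma$ of $\mathrm{PGL}_2(\mathbb F_p)$ generated by $v$ has only one line fixed by the diagonal torus. It is therefore irreducible, and
$$\Phi(g)=\frac1{p-1}\sum_{y\in\mathbb F_p^\times}\operatorname{tr}\sigma(g\,a(y)).$$
Since $n=2$, no vector of $\sigma$ is fixed by a Borel subgroup. So $\sigma$ is a principal series, a cuspidal representation, or the quadratic twist of the Steinberg representation.

Put $s(u)=u+2+u^{-1}$. The matrix $g\,a(y)$ is never scalar. By the character table, the last sum is, up to $O(1)$, a bounded linear combination of at most two sums
$$\sum_{u\in\mathbb T}\theta(u)\,\#\{y:(ay+d)^2=y\Delta s(u)\}
=\sum_{u\in\mathbb T}\theta(u)\left(\frac{s(u)(s(u)-4ad/\Delta)}{p}\right).$$
Here $\mathbb T$ is $\mathbb F_p^\times$ or the norm one subgroup of $\mathbb F_{p^2}^\times$, and $\theta$ is a non-trivial character of $\mathbb T$. Since $4ad/\Delta\ne0,4$, the function inside the Legendre symbol has two simple zeros on the torus over $\overline{\mathbb F}_p$. The Riemann hypothesis for curves therefore bounds the sum by $O(p^{1/2})$; compare \cite{Ka}. \qed

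\subsection{A majorant for the Whittaker newform}
We now allow any central character and any $n\ge1$. For $k\in wK^0$ put
$$W_k(y)=W_\pi(a(y)\,k\,a(p^{n_1})).$$
Note that $k\OO k^{-1}$ consists of the integral matrices whose lower left entry is divisible by $p^e$.

\begin{proposition}\label{p:major}
Let $q=n_0+m_1$. Then $W_k$ is supported on $p^{-q}\Z_p$, and on this set
$$|W_k(y)|^2\le2\sum_{x\bmod p^q}\Phi(k^{-1}n(x)k)\,\psi(-xy).$$
\end{proposition}

\begin{proof}
We have $k^{-1}n(x)k=1+xX$ with $X\in\OO$ nilpotent. The diagonal entries of $X$ are divisible by $p^e$. If $p^q\mid x$, then $1+xX$ lies in $\DD_{n_0}^\times$, and its upper left entry is $1$ modulo $p^{q+e}$. Since $q+e\ge a(\omega_\pi)$, it fixes $v$. This gives the support.

Let $U$ be the group of units congruent to $1$ modulo $p^q$. Then $k^{-1}a(U)k\subset\DD_{n_0}^\times$, so $|W_k|$ is constant on $yU$. This set lies in $y+\Z_p$ and has multiplicative volume at least $p^{-q}$. Therefore
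$$|W_k(y)|^2\le p^q\int_{y+\Z_p}|W_k(y')|^2d^\times y'
=\sum_{x\bmod p^q}\psi(-xy)\int\psi(xy')|W_k(y')|^2d^\times y'.$$
By unitarity of the Kirillov model, the last integral equals
$$\Phi(k^{-1}n(x)k)\int|W_\pi(a(y'))|^2d^\times y'.\qedhere$$
\end{proof}

\section{Newforms with small Hecke eigenvalues}\label{s:sieve}

From now on $\pi$ is the cuspidal representation of $\GL_2(\A)$ attached to a Hecke--Maass newform of level $N$ and eigenvalue $\frac14+t^2$. Its normalized Hecke eigenvalues are $\lambda_\pi(n)$. Put $T=1+|t|$ and $C=NT$. Fix $0<\eta<1/10$.

\subsection{Regular newforms}

\begin{definition}
We call $\pi$ \emph{$\eta$-regular} if $C\ge 2$ and
$$\sum_{\substack{C^{\eta/4}<p\le C^\eta,\ p\nmid N\\|\lambda_\pi(p)|\ge1/2}}\frac1p\ \ge\ \frac1{\log C}.$$
\end{definition}

\begin{lemma}\label{l:ampl}
Let $\pi$ be $\eta$-regular and let $1\le L\le C$. There is a set $\mathcal A$ of squarefree integers $\ell\le L$, coprime to $N$ and with at most $4/\eta$ prime factors, such that $\sum_{\ell\in\mathcal A}|\lambda_\pi(\ell)|\gg LC^{-2\eta}$.
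\end{lemma}

\begin{proof}
For bounded $C$ take $\mathcal A=\{1\}$. Otherwise, for some $X\in[C^{\eta/4},C^\eta]$, the interval $(X,2X]$ contains $\gg X/\log^2C$ of the primes in the definition. Let $k\ge0$ be maximal with $(2X)^k\le L$, and let $\mathcal A$ consist of the products of $k$ distinct such primes. Then $k\le4/\eta$, and the sum is $\gg(X/\log^2C)^k\gg LC^{-2\eta}$.
\end{proof}

\begin{proposition}\label{p:count}
For $Z\ge2$, the $\pi$ with $Z<C\le Z^2$ that are not $\eta$-regular lie in $O_\eta(1)$ classes.
\end{proposition}

The rest of this section proves this proposition. Only finitely many $\pi$ have bounded $C$, so we may assume that $Z$ is large in terms of $\eta$.

\subsection{Adjoint lifts}
By \cite{GJ}, the adjoint lift $\Ad\,\pi$ is an isobaric sum of at most three self-dual cuspidal representations. Its coefficient at $p\nmid N$ is $|\lambda_\pi(p)|^2-1$. Let $\Pi$ be one of the summands, with real coefficients $a_\Pi(n)$. Its analytic conductor is $Z^{O(1)}$. By \cite{KS}, its Satake parameters at $p\nmid N$ have modulus at most $p^{7/32}$.

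The summand $\Pi$ determines a class containing $\pi$. If $\Pi$ has degree $2$ or $3$, then it determines $\Ad\,\pi$, whose central character is trivial. It therefore determines $\pi$ up to twist \cite{Ra}. If $\Pi$ has degree $1$, then it is a quadratic character, and $\pi$ is induced from the corresponding field.

We use the following standard facts about Rankin--Selberg $L$-functions of two such summands; see \cite[Ch.~5]{IK} and \cite{ST}.
\begin{itemize}
\item $L(s,\Pi\times\Pi')$ is entire, apart from a simple pole at $s=1$ when $\Pi=\Pi'$.
\item Its local parameters at $p$ have modulus at most $p$.
\item It is $\ll(Z|s|)^{O(1)}$ for $\Re s\ge19/20$, away from $s=1$.
\item The series $-L'/L(s,\Pi\times\Pi)$ has non-negative coefficients, and it is at most $1/(s-1)+O(\log Z)$ for $1<s\le2$.
\end{itemize}
Put $z=Z^{\eta/2}$. The last fact, at $s=1+1/\log Z$, gives for each fixed $B'$
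\begin{equation}\label{e:mertens}
\sum_{z<p\le Z^{B'},\ p\nmid N}\frac{a_\Pi(p)^2}{p}\ll_{B',\eta}1.
\end{equation}

\begin{lemma}\label{l:bias}
If $Z<C\le Z^2$ and $\pi$ is not $\eta$-regular, then some summand $\Pi$ of $\Ad\,\pi$ satisfies
$$\sum_{z<p\le z^2,\ p\nmid N}\frac{a_\Pi(p)}p\le-\frac16.$$
\end{lemma}

\begin{proof}
The interval $(z,z^2]$ lies in $(C^{\eta/4},C^\eta]$. Consider the sum of $(|\lambda_\pi(p)|^2-1)/p$ over its primes $p\nmid N$. By Cauchy--Schwarz and \eqref{e:mertens}, those with $|\lambda_\pi(p)|\ge1/2$ contribute $o(1)$. The others contribute at most $-\frac34\log2+o(1)$. So the sum is less than $-1/2$, and there are at most three summands.
\end{proof}

\subsection{Proof of Proposition \ref{p:count}}
Suppose that Lemma \ref{l:bias} produces distinct $\Pi_1,\dots,\Pi_R$, from forms of levels $N^{(1)},\dots,N^{(R)}$. We show that $R\ll_\eta1$ once $Z$ is large in terms of $R$ and $\eta$. This suffices, since we may apply it with $R$ a constant exceeding that bound.

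Write $a_i=a_{\Pi_i}$ and $\mathcal N=\prod_iN^{(i)}$. In this proof all of $n,d,d',p$ are squarefree and coprime to $\mathcal N$. Put
$$h_i(n)=\frac{a_i(n)^2}{n},\qquad g_i(d)=\prod_{p\mid d}\frac{h_i(p)}{1+h_i(p)},\qquad V_Y(n)=e^{-n/Y^2}-e^{-n/Y}.$$
For large $Y$ we have $0\le V_Y\le1$, and $V_Y\ge1/5$ on $[Y,Y^2]$.

\emph{Step 1: orthogonality.} There are $\kappa_i>0$ and an absolute constant $B\ge1$ such that, uniformly in $d$ and $Y\ge2$,
\begin{equation}\label{e:orth}
\sum_{d\mid n}\frac{a_i(n)a_j(n)}{n}V_Y(n)=\delta_{ij}\,\kappa_i\,g_i(d)\log Y+O(Z^BY^{-1/20}).
\end{equation}
To see this, write
$$\sum_{d\mid n}\frac{a_i(n)a_j(n)}{n^s}=\frac{a_i(d)a_j(d)}{d^s}L(s,\Pi_i\times\Pi_j)H(s),$$
and consider the Euler product $H$ on $\Re s\ge19/20$. Its factors at primes not dividing $d\mathcal N$ are $1+O(p^{7/8-19/10})$. Its other factors are inverses of local $L$-factors. Those at primes dividing $N^{(i)}N^{(j)}$ contribute $Z^{O(1)}$, and the rest contribute at most $2^{9\omega(d\mathcal N)}$. Moreover $2^{9\omega(\mathcal N)}\le Z$ for large $Z$, and $|a_i(d)a_j(d)|\le9^{\omega(d)}d^{7/16}$.

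The Mellin transform of $V_Y$ is $\Gamma(s)(Y^{2s}-Y^s)$, which takes the value $\log Y$ at $s=0$. Moving the contour to $\Re s=-1/20$ gives \eqref{e:orth}, with $\kappa_i$ the residue of the series for $i=j$, $d=1$.

\emph{Step 2: sieve weights.} Put $Y_0=Z^{40B}$ and $D=Y_0^3$. Let $G_i=\sum h_i(d)$, summed over those $d\le D$ that have no prime factor greater than $z$. Selberg's sieve \cite[\S6.5]{IK} provides real weights $\rho_i(d)$, supported on these $d$, such that
$$\rho_i(1)=1,\qquad|\rho_i(d)|\le1,\qquad\sum_{d,d'}\rho_i(d)\rho_i(d')g_i([d,d'])=\frac1{G_i}.$$
By \eqref{e:orth} with $d=1$ and $Y=Y_0$, and then by \eqref{e:mertens},
\begin{equation}\label{e:G}
\kappa_i\log Y_0\le\sum_{n\le D}h_i(n)+o(1)\le2G_i\prod_{z<p\le D}(1+h_i(p))\ll_\eta G_i.
\end{equation}

Choose an even integer $k$, depending only on $\eta$, such that $Y=z^k$ is at least $(D^2Z^B)^{40}$. Put $\nu_i(n)=\sum_{d\mid n}\rho_i(d)$. From \eqref{e:orth} and \eqref{e:G} we get
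\begin{equation}\label{e:upper}
\sum_n\frac{V_Y(n)}{n}\Big(\sum_{i\le R}a_i(n)\nu_i(n)\Big)^2=\sum_{i\le R}\frac{\kappa_i\log Y}{G_i}+o(1)\ll_\eta R.
\end{equation}

\emph{Step 3: the lower bound.} Let $\mathcal S\subset(Y,Y^2]$ be the set of products of $k$ distinct primes from $(z,z^2]$. Then $\nu_i=1$ on $\mathcal S$, and $\sum_{n\in\mathcal S}1/n\le1$. Over this range of primes we have $\sum|a_i(p)|/p\ll_\eta1$ and $\max|a_i(p)|/p=o(1)$. So
$$\sum_{n\in\mathcal S}\frac{a_i(n)}n=\frac1{k!}\Big(\sum_{z<p\le z^2}\frac{a_i(p)}p\Big)^k+o(1)\ge\frac{7^{-k}}{k!}.$$
Here we used Lemma \ref{l:bias}; the $O_\eta(R)$ primes of $(z,z^2]$ that divide $\mathcal N$ affect its sum by $o(1)$. Now sum over $i$ and apply Cauchy--Schwarz and \eqref{e:upper}. This gives $R\ll_\eta R^{1/2}$, as required. \qed

\begin{remark}
The classes of dihedral forms come only from quadratic characters satisfying the inequality of Lemma \ref{l:bias}. The zero-free half-plane for Dirichlet $L$-functions announced in \cite{OA} excludes such characters for large $Z$. Granting it, one may read ``twist class'' for ``class'' throughout. We do not use it.
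\end{remark}

\section{Sup-norms of global newforms}\label{s:global}

\subsection{Statement of result}
Let $\phi\in\pi$ be the $L^2$-normalized adelic newform, so that $\sup|\phi|=\|f\|_\infty$. The objects of Section \ref{s:local} attached to $\pi_p$, for $p\mid N$, now carry a subscript $p$. Put $N_2=N_1/N_0$. This integer is squarefree, and $N_0M_1=\prod_pp^{q_p}$.

\begin{theorem}\label{t:main}
If $\pi$ is $\eta$-regular, then
$$\sup|\phi|\ll_{\eta,\eps}C^{2\eta+\eps}N^{1/4}N_*^{-1/8}M_1^{1/2}T^{3/8}.$$
\end{theorem}

The theorem of the introduction follows. Take $\mathcal E_\eps$ to be the set of newforms that are not $\eta$-regular, with $\eta$ small in terms of $\eps$. Then use Proposition \ref{p:count} and $C\ll N\lambda\ll C^2$.

\subsection{A generating domain}
Let $\F$ be the set of $z=x+iy$ such that
$$y\ge\frac{\sqrt3}{2N_2},\qquad|cz+d|^2\ge\frac1{N_2}\quad\text{for all }(c,d)\in\Z^2\setminus\{0\}.$$
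For $z\in\F$ and $k=(k_p)\in\prod_{p\mid N}wK^0_p$, let $g_{k,z}$ have the component $k_pa(p^{n_{1,p}})$ at $p\mid N$, the component $n(x)a(y)$ at infinity, and the component $1$ elsewhere.

By \cite[\S3.2]{Sa}, every value of $|\phi|$ equals some $|\phi'(g_{k,z})|$. Here $\phi'$ is the normalized newform in a twist of $\pi$ with the same $N$, $M$ and $T$, and the twisting character is unramified outside $N$. Such a twist is again $\eta$-regular. So it suffices to bound $\phi(g_{k,z})$.

\subsection{Proof of the theorem from two bounds}

\begin{proposition}\label{p:whit}
For every $\pi$,
$$|\phi(g_{k,z})|^2\ll C^\eps N_0M_1\Big(\frac Ty+\frac{T^{1/3}}{N_*^{1/2}}\Big).$$
\end{proposition}

\begin{proposition}\label{p:ampl}
For $\eta$-regular $\pi$ and $1\le L\le C$,
$$|\phi(g_{k,z})|^2\ll C^{4\eta+\eps}\,\frac{N_1M_1T}{L}\Big(1+\frac{L(N_2^{-1/2}+y)}{(N_*T)^{1/2}}+\frac{L^2}{N_2(N_*T)^{1/2}}\Big).$$
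\end{proposition}

Take $L=N_2^{1/2}(N_*T)^{1/4}$, so that
$$N_1M_1T/L=N^{1/2}N_*^{-1/4}M_1T^{3/4}.$$
If $y\le L/N_2$, the bracket in Proposition \ref{p:ampl} is bounded. If $y>L/N_2$, both terms in Proposition \ref{p:whit} are at most $C^\eps N_1M_1T/L$. This proves Theorem \ref{t:main}.

\subsection{The bound via the Whittaker expansion}
Put $Q=N_0M_1$ and $W(n)=\prod_{p\mid N}W_{k_p}(n/Q)$ for integers $n\ne0$.

\begin{lemma}\label{l:interval}
For every interval $I$ of length $|I|$,
$$\sum_{0\ne n\in I}|W(n)|^2\ll N^\eps\big(|I|+QN_*^{-1/2}\big).$$
\end{lemma}

\begin{proof}
Put $c(b)=\prod_{p\mid N}\Phi_p(k_p^{-1}n(b)k_p)$. By Proposition \ref{p:major} and the Chinese remainder theorem,
$$|W(n)|^2\le2^{\omega(N)}\sum_{b\bmod Q}c(b)\,e^{\pm2\pi ibn/Q},$$
and the right side is non-negative for all $n\in\Z$.

Let $p\mid N_*$. If $k_p^{-1}n(b)k_p\in\DD_i$, then $p^i\mid b$ by \eqref{e:nilp}. If it lies in $\DD_i'$, then $p^i$ divides its trace, which is $2$. So Proposition \ref{p:decay} gives
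$$c(b)\ll N^\eps\gcd(b,N_*)N_*^{-1/2}.$$

Let $H=|I|+1$. Majorize $I$ by a non-negative Schwartz function whose Fourier transform is $O(H)$ and is supported in $[-1/H,1/H]$. Poisson summation bounds our sum by
$$O\Big(2^{\omega(N)}H\sum_{|b|\le Q/H}|c(b)|\Big)\ll N^\eps\big(H+QN_*^{-1/2}\big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:whit}]
For $n\neq0$ write $|n|=n'n''$, where $n'$ is coprime to $N$ and $n''\mid N^\infty$. Put $\xi(n)=(n'')^{1/2}|\lambda_\pi(n')|$. As in \cite[\S3.4]{Sa}, the Whittaker expansion and the Hoffstein--Lockhart bound give
$$\phi(g_{k,z})\ll C^\eps e^{\pi|t|/2}\Big(\frac yQ\Big)^{1/2}\sum_{n\ne0}\xi(n)\,|W(n)|\,\Big|K_{it}\Big(\frac{2\pi|n|y}Q\Big)\Big|,$$
and Rankin--Selberg theory gives $\sum_{0<|n|\le X}\xi(n)^2\ll X(CX)^\eps$. The frequencies lie in $Q^{-1}\Z$ by Proposition \ref{p:major}.

Put $F(u)=\min(T^{1/3},|u/T-1|^{-1/2})$. The standard Bessel estimates give
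$$e^{\pi|t|}|K_{it}(u)|^2\ll\begin{cases}u^{-1}F(u)&\text{if }u\le4T,\\ e^{-u}&\text{if }u>4T.\end{cases}$$
For the first case with $|t|\ge1$ see \cite[(3.1)]{Te}. The other cases follow from $|K_{it}|\le K_{1/2}$.

Split the sum into dyadic ranges of $u=2\pi|n|y/Q$ and apply Cauchy--Schwarz in each. There are $O(\log 2C)$ ranges with $u\le4T$. The square of the contribution of each one is
$$\ll C^\eps\sum_{0<|n|\le4TQ/(2\pi y)}|W(n)|^2F\Big(\frac{2\pi|n|y}Q\Big).$$
The sets $\{F\ge\text{const}\}$ are intervals. So by Lemma \ref{l:interval} this is
$$\ll C^\eps\Big(\frac Qy\int_0^{4T}F(u)\,du+QN_*^{-1/2}\max F\Big)\ll C^\eps Q\Big(\frac Ty+\frac{T^{1/3}}{N_*^{1/2}}\Big).$$
For a range $U<u\le2U$ with $U\ge4T$, the square of the contribution is $\ll C^\eps U^3e^{-U}Q(1/y+N_*^{-1/2})$. These contributions have an acceptable sum.
\end{proof}

\subsection{Counting matrices}
Let $\mathcal R$ be the order of integral matrices with lower left entry divisible by $N_2$. Its completion at $p\mid N$ is $k_p\OO_pk_p^{-1}$.

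Let $j\mid N_*$. For each $p^i\,\|\,j$ choose one of $\DD_i$ and $\DD_i'$, the second being allowed only if $n_p$ is even. Let $\LL$ be the set of $\gamma\in\mathcal R$ such that $k_p^{-1}\gamma k_p$ lies in the chosen lattice for each $p\mid j$. We call $\LL$ a \emph{lattice of type $j$}. It contains $j\mathcal R$ and has index $j^2$ in $\mathcal R$. There are at most $2^{\omega(j)}$ such lattices. Put $u(z,z')=|z-z'|^2/(4\,\Im z\,\Im z')$.

\begin{lemma}\label{l:count}
Let $\LL$ have type $j$, and let $z\in\F$, $A\ge1$ and $0<\delta\le1$. The number of $\gamma\in\LL$ with $0<\det\gamma\le A^2$, $\gcd(\det\gamma,j)=1$ and $u(z,\gamma z)\le\delta^2$ is
$$\ll A^2+\frac{A^3\delta(N_2^{-1/2}+y)}{j}+\frac{A^4\delta^2}{N_2j^2}.$$
\end{lemma}

\begin{proof}
Let $\sigma=n(x)a(y)$. Define the length $\|\gamma\|$ of a real matrix $\gamma=\mat abcd$ to be the Euclidean length of
\begin{equation}\label{e:conj}
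\sigma^{-1}\gamma\sigma=\begin{bmatrix}a'&b'\\c'&d'\end{bmatrix}=\begin{bmatrix}a-cx&(b+(a-d)x-cx^2)/y\\cy&cx+d\end{bmatrix}.
\end{equation}
Put $\alpha=\frac12(a'+d'+i(b'-c'))$ and $\beta=\frac12(a'-d'+i(b'+c'))$. Then $\det\gamma=|\alpha|^2-|\beta|^2$ and $u(z,\gamma z)=|\beta|^2/\det\gamma$. So our matrices lie in the convex body
$$\mathcal B=\{|\alpha|\le2A,\ |\beta|\le A\delta\}.$$
Let $\mu_1\le\dots\le\mu_4$ be the successive minima of $\LL$ with respect to $\mathcal B$. By Minkowski's second theorem, $\mu_1\mu_2\mu_3\mu_4\asymp N_2j^2/(A^4\delta^2)$.

\emph{Case $\mu_3\le1$.} Here
$$\#(\LL\cap\mathcal B)\ll\prod_{l=1}^4(1+\mu_l^{-1})\ll\frac{A^4\delta^2}{N_2j^2}(1+\mu_4).$$
We bound $\mu_4$ by duality for the trace form. The dual lattice $\LL^*$ lies in $j^{-1}\mathcal R^*$, where $\mathcal R^*$ consists of the matrices with $a,c,d,N_2b\in\Z$.

Let $0\ne\gamma\in\mathcal R^*$. If $(c,d)\ne0$, then $\|\gamma\|\ge|cz+d|\ge N_2^{-1/2}$. If $c=d=0$ and $a\ne0$, then $\|\gamma\|\ge1$. Otherwise $\|\gamma\|\ge1/(N_2y)$. The polar body of $\mathcal B$ lies in a ball of radius $O(1/(A\delta))$. So Mahler's transference theorem gives
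$$\mu_4\ll\frac{j(N_2^{1/2}+N_2y)}{A\delta},$$
and the bound follows.

\emph{Case $\mu_3>1$.} Now $\LL\cap\mathcal B$ spans a space $P$ of dimension at most $2$. We may assume that it contains one of the matrices being counted, say $\gamma_1$. By \eqref{e:conj} and $N_2y\ge\sqrt3/2$, every element of $\mathcal R\setminus\R E$ is at distance $\gg1+|c|y$ from the line $\R E$.

If $E\notin P$, then the points of $\LL\cap P$ are $\gg1$ apart. So $O(A^2)$ of them lie in $\mathcal B$.

If $E\in P$, write $\LL\cap P=\Z\gamma_0+\Z b_0E$ with $b_0\ge1$, and let $c_0$ be the lower left entry of $\gamma_0$. Since $\gamma_1\notin\R E$, the body $\mathcal B$ meets $O(A/(1+|c_0|y))$ cosets of $\Z b_0E$. It meets each one in $O(1+A\delta y/b_0)$ points. If $c_0\ne0$, the total is $O(A^2)$.

If $c_0=0$, then $\gamma_1$ is upper triangular. For $p^i\,\|\,j$, the nilpotent matrix $\gamma_1^{-1}b_0E$ is a $p$-adic unit multiple of $b_0E$, and it lies in $k_p\DD_ik_p^{-1}$. So $j\mid b_0$ by \eqref{e:nilp}. The total is then $O(A+A^2\delta y/j)$.
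\end{proof}

\subsection{The amplified pre-trace formula}
Let $\mathcal A$ be as in Lemma \ref{l:ampl}. For $\ell\in\mathcal A$ let $\kappa_\ell$ be the usual element of the Hecke algebra away from $N$. It is supported on the double coset of $a(\ell)$ modulo the centre, and has modulus $\ell^{-1/2}$ there. Its eigenvalue on $\phi$ has modulus $|\lambda_\pi(\ell)|$.

Choose $c_\ell$ of modulus $1$ so that $\kappa'=\sum_\ell c_\ell\kappa_\ell$ has the eigenvalue
$$\Lambda=\sum_{\ell\in\mathcal A}|\lambda_\pi(\ell)|\gg LC^{-2\eta}.$$
Put $\kappa_{\rm ur}=\kappa'*(\kappa')^*$.

By \cite[\S2.6]{Sa}, convolution with $\overline{\Phi_p}$ on $K^0_p$ is a scalar $\gg p^{-n_{1,p}-m_{1,p}}$ times an orthogonal projection that fixes $v_p$. By \cite[Lemma 2.1]{Te}, there is a point-pair invariant $\kappa_\infty$, supported on $u\le1$, with
$$\kappa_\infty(u)\ll T\min\big(1,(T^2u)^{-1/4}\big),$$
whose spherical transform is non-negative and is $\gg1$ at $t$. With these test functions, the pre-trace inequality of \cite[\S3.6]{Sa} reads
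\begin{equation}\label{e:pretrace}
\Lambda^2|\phi(g_{k,z})|^2\ll N^\eps N_1M_1\sum_\gamma|\kappa_{\rm ur}(\gamma)\,\kappa_\infty(u(z,\gamma z))|\prod_{p\mid N}|\Phi_p(k_p^{-1}\gamma k_p)|.
\end{equation}
The sum is over primitive $\gamma\in\mathcal R$ whose determinant is positive and coprime to $N$. Unlike \cite{Sa}, we keep the last product.

\subsection{Conclusion}
We now prove Proposition \ref{p:ampl}. Let $\gamma$ be primitive of determinant $n$. By the Hecke relations, $\kappa_{\ell_1}*\kappa_{\ell_2}^*(\gamma)\ll n^{-1/2}$, and this value is zero unless $n=\ell_1\ell_2/d^2$ for some $d\mid\gcd(\ell_1,\ell_2)$. For given $n$ there are $O(n^\eps)$ choices of $(\ell_1/d,\ell_2/d)$ and at most $L/\sqrt n$ choices of $d$. So only $n\le L^2$ occur, and
$$\kappa_{\rm ur}(\gamma)\ll L^{1+\eps}/n.$$

Put $j=\prod_{p\mid N_*}p^{i(k_p^{-1}\gamma k_p)}$. Then $\gamma$ lies in a lattice of type $j$. By Proposition \ref{p:decay}, the product in \eqref{e:pretrace} is $\ll N^\eps\min(1,jN_*^{-1/2})$.

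Split the sum in \eqref{e:pretrace} according to this lattice, the dyadic size $A\ll L$ of $\sqrt n$, and the dyadic size $\delta$ of $\max(T^{-1},u^{1/2})$. There are $O(C^\eps)$ pieces. By Lemma \ref{l:count}, each of them is
\begin{align*}
&\ll C^\eps\,\frac{L}{A^2}\,\frac{T}{(T\delta)^{1/2}}\,\min\Big(1,\frac j{N_*^{1/2}}\Big)\Big(A^2+\frac{A^3\delta(N_2^{-1/2}+y)}{j}+\frac{A^4\delta^2}{N_2j^2}\Big)\\
&\ll C^\eps LT\Big(1+\frac{L(N_2^{-1/2}+y)}{(N_*T)^{1/2}}+\frac{L^2}{N_2(N_*T)^{1/2}}\Big).
\end{align*}
Dividing \eqref{e:pretrace} by $\Lambda^2\gg L^2C^{-4\eta}$ gives Proposition \ref{p:ampl}. This completes the proof of Theorem \ref{t:main}. \qed

\end{document}
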